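\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\epsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Global Existence and Uniqueness Beyond Blow-Up for the Critical Patlak-Keller-Segel Model in Three and Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $L^1$-critical Patlak-Keller-Segel model in $\R^d$, $d\ge3$, is globally well-posed for every mass, through all of its singularities and without any symmetry assumption. Each solution has exactly one continuation as a measure which conserves mass and center of mass near its singular points. The continuation depends continuously on the data and is the limit of the models with mollified interaction. It consists of a density and finitely many moving point masses, each strictly heavier than the critical mass, which may grow and collide but never split or dissolve. There are only finitely many singular times. Above the critical mass the whole population ends up at its center of mass, and for compactly supported data it does so in finite time.
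\end{abstract}

\section{Introduction}

Blow-up in the Patlak-Keller-Segel (PKS) model of chemotaxis represents the formation of a dense aggregate of cells. It is the beginning of the process that the model is meant to describe, yet it is where the existence theory stops. We study what happens afterwards for
\begin{equation}\label{PKS}
\left\{\begin{array}{l}
u_t+\nabla\cdot(u\nabla c)=\Delta u^m,\qquad m=2-2/d,\quad d\ge3,\\
-\Delta c=u,\\
u(0)=u_0\in L^1_+(\R^d;(1+|x|^2)dx)\cap L^\infty(\R^d).
\end{array}\right.
\end{equation}
This is the scale-invariant problem in the terminology of Bedrossian and Kim \cite{BK}. Blanchet, Carrillo and Lauren\c{c}ot \cite{BCL} found its critical mass $M_c$: solutions of mass at most $M_c$ are global, and solutions of negative free energy blow up. In \cite{BK} a mass comparison argument gives blow-up for radial data of any supercritical mass, and the threshold is extended to inhomogeneous media. It is also shown there that blow-up always concentrates at least the critical mass. Sugiyama \cite{Sug} developed an $\e$-regularity theory for degenerate PKS systems. Self-similar blow-up with a continuous range of collapsed masses was constructed in \cite{BL,SV}. All of these results concern the solution up to its first singular time.

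\medskip

Continuation past blow-up has mostly been studied in the plane. Vel\'azquez \cite{Vel} formally derived a system in which point masses interact with a diffuse density. Dolbeault and Schmeiser \cite{DS} and Luckhaus, Sugiyama and Vel\'azquez \cite{LSV} constructed global measure-valued solutions as subsequential limits of regularized models, and showed that different types of regularization lead to different limits. The planar theory rests on a symmetrized weak formulation (see \cite{SS}), whose kernel is bounded. For $d\geq 3$ that kernel is of size $|x-y|^{2-d}$, and the pressure $u^m$ is undefined on a Dirac mass, so both terms of the equation lose their meaning. In higher dimensions we know of continuations only under radial symmetry, where the problem reduces to a scalar equation for the mass function. See the formal analysis of Chavanis and Sire \cite{CS} and, for linear diffusion, the recent work of Fl\"uchter \cite{Flu}.

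\medskip

We give a complete continuation theory for \eqref{PKS}. The notion of solution asks very little: the equation holds away from the atoms, and near the atoms it is tested only against affine functions. No energy inequality and no rule for collisions is imposed. Nevertheless the solution exists for all time and is unique (Theorem \ref{thm:GWP}). We describe its structure (Theorem \ref{thm:structure}), show that it is the limit of mollified models (Theorem \ref{thm:approx}), and determine its final state (Theorem \ref{thm:collapse}).

\medskip

Existence is proved in \S\ref{sec:GE}. The difficulty is compactness in time, since the forces inside an aggregate are unbounded and could in principle move mass infinitely fast. We exclude this by examining the instant at which the second moment is largest.

\medskip

The next task is to show that an aggregate cannot come apart. The free energy is of no direct help, because it equals $-\infty$ as soon as an atom is present. In \S\ref{sec:MC} we prove a comparison principle for the mass in moving balls, which needs no symmetry. In \S\ref{sec:persist} we combine it with an induction on the mass of the atom. An extremal counterexample must have atoms which absorb nothing, and for such a solution a renormalized energy is available. It leads to a self-similar or stationary profile, which we rule out. This last step uses a first-order form of the continuous Steiner symmetrization of Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}, and a Jensen inequality in the manner of Calvez, Carrillo and Hoffmann \cite{CCH}.

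\medskip

Uniqueness is proved in \S\ref{sec:unique}. As in \cite{BS,BRB} we use the monotonicity of the diffusion in $\dot H^{-1}$. The drift near an atom has a gradient of size $|x|^{-d}$, so the usual estimate fails. However, an atom is a sink, and transport into a sink damps a weight which vanishes there. The weight $|x|^\alpha$ overcomes the stretching if $\alpha>2d-2$, and it is compatible with the Calder\'on-Zygmund theory if $\alpha<2d$. We take $\alpha=2d-1$.

\subsubsection*{Notation}

Balls $B_r(x)$ are open, $\bar B_r(x)$ is the closure, and $\sigma$ is the area of the unit sphere. We write
\[
\N(x)=\frac{|x|^{2-d}}{(d-2)\sigma},\qquad K(x)=\nabla\N(x)=-\frac{x}{\sigma|x|^d},
\]
and set $\N(0)=0$ and $K(0)=0$, so that an atom does not act on itself. All measures are non-negative and of mass at most a fixed number $M$, unless they are differences. Constants $C,c>0$ depend only on $d$ and $M$ unless we say otherwise. Vague and narrow convergence refer to test functions in $C_c$ and $C_b$. To \emph{rescale} about $(t_0,x_0)$ by $r$ is to replace $u$ by $r^du(t_0+r^dt,x_0+rx)$, and similarly for measures. This preserves the equation and the mass.

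\subsection{Background}

The free energy is $\F(u)=\frac1{m-1}\int u^m-\frac12\int u\,\N*u$, and the pressure is $p=\frac m{m-1}u^{m-1}$. A \emph{weak solution} is a solution in $L^\infty_t(L^1\cap L^\infty)$ with $\nabla u^m\in L^2_{t,x}$. We use three known results.

\begin{theorem}[Local Theory \cite{BRB}]\label{thm:loc}
Problem \eqref{PKS} has a unique weak solution on a maximal interval $[0,T_+)$. It conserves mass, it is unbounded if $T_+<\infty$, and
\[
\F(u(t))+\int_0^t\!\!\int u|\nabla p-\nabla c|^2\le\F(u_0).
\]
\end{theorem}

\begin{theorem}[Sharp Hardy-Littlewood-Sobolev Inequality \cite{BCL}]\label{thm:HLS}
For $0\le h\in L^1\cap L^m$,
\[
\frac12\int h\,\N*h\le\Big(\frac{\|h\|_1}{M_c}\Big)^{2/d}\frac1{m-1}\int h^m .
\]
Equality holds for a continuous, radial, non-increasing, compactly supported function $V$ of mass $M_c$.
\end{theorem}

\begin{theorem}[H\"older Continuity \cite{KZ,HZ}]\label{thm:holder}
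Let $0\le u\le A$ be a weak solution of $u_t+\nabla\cdot(uf)=\Delta u^m$ in $(-1,0]\times B_1$, with $|f|\le A$. Then $u$ is H\"older continuous in $(-1/4,0]\times B_{1/2}$, with exponent and norm depending only on $d$ and $A$.
\end{theorem}

In the last setting, testing with $u^m$ times a cut-off gives the Caccioppoli inequality: the local $L^2$ norm of $\nabla u^m$ is at most $C(A)\sup u$.

\begin{definition}[Measure Solution]\label{def:sol}
Let $J$ be an open interval and $(\mu_t)_{t\in J}$ a narrowly continuous family of measures of constant mass. Its \emph{singular set} is the closed set $S=\{(t,x):\mu_t(\{x\})\ge M_c\}$. We call $\mu$ a \emph{measure solution} if the following hold.
\begin{itemize}
\item[(i)] Off $S$ we have $\mu_t=u(t,x)dx$, with $u\in L^\infty_{loc}$ and $\nabla u^m\in L^2_{loc}$ in $(J\times\R^d)\setminus S$.
\item[(ii)] For every $\phi\in C_c^\infty(J\times\R^d)$ with $\nabla_x^2\phi=0$ in a neighborhood of $S$,
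\begin{equation}\label{weak}
\int_J\Big[\int\phi_t\,d\mu_t+\int u^m\Delta\phi\,dx+\frac12\iint K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,d\mu_t\,d\mu_t\Big]dt=0 .
\end{equation}
\end{itemize}
\end{definition}

The restriction on $\phi$ makes all the integrals converge absolutely. We always write $u$ for the density and $f=K*\mu_t$ for the drift. Off $S$ the drift is locally bounded and $u_t+\nabla\cdot(uf)=\Delta u^m$, so $u$ is continuous there.

We also consider the regularized equation
\begin{equation}\label{reg}
u_t+\nabla\cdot(u\,K_\e*u)=\Delta u^m,\qquad K_\e=\nabla\N_\e,\quad \N_\e=\N*\varrho_\e ,
\end{equation}
where $\varrho_\e$ is any smooth radial probability density supported in $B_\e$. It has a unique global weak solution \cite{BS}. By Newton's theorem $0\le\N_\e\le\N$, and $K_\e$ equals $K$ times a factor in $[0,1]$ which is $1$ outside $B_\e$.

\subsection{Summary of Results}\label{sec:results}

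Let $u_0$ be as in \eqref{PKS}, with mass $M>0$ and center of mass $\bar x$.

\begin{theorem}[Global Well-Posedness]\label{thm:GWP}
There is exactly one measure solution on $(0,\infty)$ which agrees with the weak solution of \eqref{PKS} for small times. It agrees with it on all of $(0,T_+)$.
\end{theorem}

\begin{theorem}[Structure of the Solution]\label{thm:structure}
Write this solution as $\mu_t=u(t)dx+\sum_ja_j(t)\delta_{X_j(t)}$.
\begin{itemize}
\item[(i)] Every atom has mass strictly greater than $M_c$. It is continued to later times by a single atom of at least the same mass.
\item[(ii)] There are at most $C(d,M)$ exceptional times, the first of which is $T_+$ if $T_+<\infty$. On each complementary open interval the number of atoms is constant, $\|u(t)\|_\infty$ is locally bounded, the $a_j$ are non-decreasing, and the $X_j$ are locally Lipschitz with
\begin{equation}\label{ODE}
\dot X_j=(K*u)(X_j)+\sum_{k\ne j}a_kK(X_j-X_k).
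\end{equation}
\item[(iii)] If $T_+<\infty$, then $\F(u(t))\to-\infty$ as $t\nearrow T_+$.
\end{itemize}
\end{theorem}

Part (iii) gives a negative answer to the question in \cite{BK} of whether the energy can be positive at the blow-up time.

\begin{theorem}[Approximation and Stability]\label{thm:approx}
Let $u_0^n$ be data as in \eqref{PKS}, bounded in $L^\infty$ and converging to $u_0$ in $L^1$. Let $\mu^n$ be the corresponding solutions of \eqref{reg} with $\e_n\to0$, or the corresponding measure solutions. Then $\mu^n_t\to\mu_t$ narrowly, locally uniformly in $t\in[0,\infty)$. The densities converge locally uniformly in $((0,\infty)\times\R^d)\setminus S$.
\end{theorem}

\begin{theorem}[Total Collapse]\label{thm:collapse}
Let $M>M_c$. Then $T_+<\infty$. For large $t$ there is exactly one atom, and
\[
M-a_1(t)=o(t^{-2/d}),\qquad X_1(t)\to\bar x\qquad\text{as }t\to\infty .
\]
If $u_0$ is supported in a ball of radius $R$, then $\mu_t=M\delta_{\bar x}$ for all $t\ge C(d,M)R^d$.
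\end{theorem}

The statement $T_+<\infty$ is a by-product of the continuation theory. For non-radial data it is listed as open in \cite{CCY}.

\begin{remark}
Collisions do occur. Take two bumps of supercritical mass, supported in unit balls which are far apart. By Lemma \ref{lem:speed} and Proposition \ref{prop:form} each forms its own atom, and by Theorem \ref{thm:collapse} the two must merge.
\end{remark}

\begin{remark}
Conservation of the center of mass is used throughout. We make no claim about regularizations which violate it, such as a saturated mobility, or about the inhomogeneous models of \cite{BK}, in which an aggregate exerts a force on itself.
\end{remark}

\section{Global Existence}\label{sec:GE}

In this section a \emph{solution} is either a measure solution or a weak solution of \eqref{reg}. In the second case $S$ is empty and $K_\e$ replaces $K$. All constants are independent of $\e$.

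\subsection{Regularity in Space and Time}

The first lemma is a form of the $\e$-regularity theorem of \cite{Sug}.

\begin{lemma}\label{lem:eps}
For each $\theta\in(0,1]$ there is $\e(\theta)\in(0,M_c)$ such that, if $\mu_t(B_r(x_0))\le\e(\theta)$ for $t_0-r^d<t\le t_0$, then $u(t_0,x_0)\le\theta r^{-d}$.
\end{lemma}

\begin{proof}
Take $r=1$ and $(t_0,x_0)=(0,0)$, and suppose $u(0,0)>\theta$. Put $\rho=\max(|x|,|t|^{1/d})$ and maximize $(1/2-\rho)^du$ over $\{\rho\le1/2,\ t\le0\}$. Let $(t_1,x_1)$ be a maximum point, $L=u(t_1,x_1)$ and $2s=1/2-\rho(t_1,x_1)$. Then $s^dL\ge4^{-d}\theta$, and $u\le2^dL$ on $(t_1-s^d,t_1]\times B_s(x_1)$.

Rescale about $(t_1,x_1)$ by the radius $\ell\le s$ with $\ell^dL=4^{-d}\theta$. The new solution is at most $1$ on $(-1,0]\times B_1$ and equals $4^{-d}\theta$ at the origin. Its drift is bounded by $C$ in $B_{1/2}$. By Theorem \ref{thm:holder} its mass in $B_1$ at time $0$ is at least $c(\theta)>0$. This is a contradiction if $\e(\theta)<c(\theta)$.
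\end{proof}

Set $\e_0=\e(1)$. The measures $\mu_t$ are tight on compact time intervals. On such intervals, therefore, $u$ is bounded at any fixed distance from $S$ and tends to $0$ as $|x|\to\infty$.

\begin{lemma}[Continuity in Time]\label{lem:time}
For every solution and every $\phi\in C_c^\infty(\R^d)$,
\begin{equation}\label{time}
\Big|\int\phi\,d(\mu_t-\mu_s)\Big|\le C\|\nabla^2\phi\|_\infty|t-s|^{2/d}.
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that the time interval is $[0,1]$. We will choose a small $\kappa$ and a large $A$, depending on $d$ and $M$. Put $\e_1=\e_0/4$ and $A'=A(100/\kappa)^{1+M^2/\kappa}$. Take $R\ge100A'$ such that $\mu_t(\R^d\setminus B_{R/2})<\e_1/2$ on $[0,1]$. Take $\phi_R\in C_c^\infty$ equal to $|x|^2$ on $B_R$, with $\|\nabla^2\phi_R\|_\infty\le C$. Let $t_*$ maximize $\int\phi_R\,d\mu_t$ on $[0,1]$, and put $\nu=\mu_{t_*}$.

\emph{Step 1: separated clusters.} By the pigeonhole principle there is $r\in[A,A']$ such that the set $\{\kappa r<|x-y|\le100r\}$ has $\nu\otimes\nu$-measure at most $\kappa$. Call $y$ \emph{good} if
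\[
\nu(\bar B_{100r}(y)\setminus\bar B_{\kappa r}(y))\le\kappa/\e_1,\qquad \nu(\bar B_{\kappa r}(y))\ge\e_1/2 .
\]
Let $\kappa<\e_1^2/2$. By Chebyshev's inequality every ball of radius $r$ and mass greater than $\e_1$ contains a good point. The distance between two good points is at most $2\kappa r$ or at least $99r$. Let $\{x_j\}$ be a maximal $99r$-separated family of good points. It has at most $2M/\e_1$ elements, $B_{10r}(x_j)\subset B_R$, and
\begin{equation}\label{clusters}
\sum_j\int_{B_{10r}(x_j)}|x-x_j|^2d\nu\le C\kappa r^2,\qquad \nu(B_r(x))\le\e_1\ \text{ for }x\notin\bigcup_jB_{2r}(x_j).
\end{equation}

\emph{Step 2: continuity argument.} Let $\Omega=\R^d\setminus\bigcup B_{3r}(x_j)$. Let $[s',t']\ni t_*$ be the largest subinterval of $[0,1]$ on which $\mu_t(B_{r/2}(x))\le\e_0$ for all $x\in\Omega$. By Lemma \ref{lem:eps}, $u\le(t-s')^{-1}$ in $\Omega$.

Suppose $\phi$ is affine on each $B_{4r}(x_j)$. The kernel in \eqref{weak} is at most $C\|\nabla^2\phi\|_\infty|x-y|^{2-d}$, and it vanishes when $|x-y|\le1$ unless both points are in $\Omega$. So the last two terms of \eqref{weak} are at most $C\|\nabla^2\phi\|_\infty(t-s')^{2/d-1}$, which is integrable. Thus
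\begin{equation}\label{affine}
\Big|\int\phi\,d(\mu_t-\nu)\Big|\le C\|\nabla^2\phi\|_\infty\qquad\text{on }[s',t'].
\end{equation}
Let $\zeta_j$ be a cut-off equal to $1$ on $B_{6r}(x_j)$ and supported in $B_{10r}(x_j)$. Apply \eqref{affine} to $\phi_R-\sum\zeta_j|x-x_j|^2$. By the choice of $t_*$,
\[
\sum_j\int\zeta_j|x-x_j|^2d\mu_t\le C\kappa r^2+C .
\]
Hence $B_{6r}(x_j)\setminus B_{2r}(x_j)$ has mass at most $C\kappa+C/r^2$. If $x\notin\bigcup B_{5r}(x_j)$, apply \eqref{affine} to a cut-off supported in $B_r(x)$ and use \eqref{clusters}. For small $\kappa$ and large $A$ we obtain $\mu_t(B_{3r/4}(x))\le\e_0/2$ for all $x\in\Omega$. By narrow continuity, $[s',t']=[0,1]$.

Finally, a general $\phi$ can be made affine on each $B_{4r}(x_j)$ by a change of size $Cr^2\|\nabla^2\phi\|_\infty$ which multiplies $\|\nabla^2\phi\|_\infty$ by at most $C$. Since $r\le A'$, \eqref{time} follows from \eqref{affine}.
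\end{proof}

In particular a solution extends continuously to the finite endpoints of $J$, and we will speak of solutions on closed intervals. Applying \eqref{time} to truncations of $x$ and $|x|^2$ shows that a finite second moment stays finite and changes by at most $C|t-s|^{2/d}$. The center of mass is then conserved.

\subsection{The Local Energy}

\begin{definition}
A solution is \emph{quiet} in $J'\times B$ if its singular set there consists of finitely many (possibly zero) disjoint continuous graphs $x=X_j(t)$, $t\in J'$, each of constant mass, and $u=0$ in a neighborhood of each graph.
\end{definition}

For a quiet solution \eqref{weak} gives $\dot X_j=f(X_j)$. Thus $\mu_t$ satisfies the continuity equation with velocity $v$, where $v=f-\nabla p$ on $\{u>0\}$ and $v=f$ at the atoms.

Fix a cut-off $\chi$ equal to $1$ on $B_2$ and supported in $B_3$. Put $w=\chi\mu_t$, $g=K*((1-\chi)\mu_t)$, $\tilde v=v-g/2$ and
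\[
F=\frac1{m-1}\int\chi u^m-\frac12\iint\N(x-y)\,dw\,dw,\qquad I=\int|x|^2dw .
\]

\begin{lemma}\label{lem:energy}
Let $\mu$ be quiet in $J'\times B_4$, with no atom in $B_4\setminus B_1$. Suppose $u\le e$ in $B_4\setminus B_1$ and $|g|\le e$ in $B_3$. Then
\begin{equation}\label{energy}
F'=-\int|\tilde v|^2dw+O(e),\qquad I'=2\int x\cdot\tilde v\,dw+O(e)=2(d-2)F+O(e),
\end{equation}
with constants that stay bounded when $e$ does. For \eqref{reg} the first identity holds with $\N_\e$ in $F$, and $I'\ge2d\int\chi u^m-(d-2)\iint\N\,dw\,dw-Ce$.
\end{lemma}

\begin{proof}
Differentiate $\int\chi u^m$ by testing with $\chi(u+\delta)^{m-1}$ and letting $\delta\to0$. Since $v-g=K*w-\nabla p$, we get
\[
F'=-\int v\cdot(v-g)\,dw+\int(p-\N*w)\,uv\cdot\nabla\chi .
\]
Here $v\cdot(v-g)=|\tilde v|^2-|g|^2/4$. In the last integral $uv=uf-\nabla u^m$, and $p\nabla u^m$ is a multiple of $\nabla u^{2m-1}$. The functions $f$, $\N*w$ and $K*w$ are bounded on the support of $\nabla\chi$. One integration by parts shows that this integral is $O(e)$. In the same way $I'=2\int x\cdot v\,dw+O(e)$, and
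\[
2\int x\cdot v\,dw=2d\int\chi u^m+\iint(x-y)\cdot K(x-y)\,dw\,dw+O(e).
\]
Now use $x\cdot K_\e\ge x\cdot K=-(d-2)\N$ and $2d=2(d-2)/(m-1)$.
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{prop:compact}
Let $\mu^n$ be measure solutions, or solutions of \eqref{reg} with $\e_n\to0$, on intervals exhausting $\bar J$. A subsequence converges vaguely, locally uniformly in $t\in\bar J$, to a measure solution $\mu$. The densities converge in a H\"older norm on compact subsets of $(J\times\R^d)\setminus S$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:time} a subsequence converges and the limit satisfies \eqref{time}. So the limit has constant mass and is narrowly continuous.

Let $(t_0,x_0)\notin S$. After a rescaling about this point there are $\delta,\tau>0$ such that
\[
\mu^n_t(B_5)\le M_c-\delta,\qquad \mu^n_t(B_5\setminus B_{1/2})\le\e_0
\]
for $|t|\le3\tau$ and large $n$. Then $\mu^n$ has no atoms in $B_5$. By Lemma \ref{lem:eps}, Lemma \ref{lem:energy} applies for $|t|\le2\tau$ with $e$ bounded independently of $n$. Since $\chi^m\le\chi$, Theorem \ref{thm:HLS} gives
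\[
I'\ge c_\delta\int\chi u^m-C_\tau,\qquad c_\delta\int\chi u^m\le F\le C\int\chi u^m,\qquad F'\le C_\tau .
\]
As $0\le I\le9M$, the first inequality bounds $\int\chi u^m$ at some time in $[-2\tau,-\tau]$. The other two then bound it on $[-\tau,\tau]$. So small balls have uniformly small mass, and Lemma \ref{lem:eps} bounds $u^n$ uniformly near $(t_0,x_0)$.

Theorem \ref{thm:holder} and the Caccioppoli inequality now give the convergence of the densities and Definition \ref{def:sol}(i). We may pass to the limit in \eqref{weak}. Indeed, near each point of the diagonal either the kernel vanishes or the densities are uniformly bounded, and away from the diagonal the kernel is continuous and vanishes at infinity.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{thm:GWP}]
Weak solutions of \eqref{PKS} and \eqref{reg} satisfy $\frac d{dt}\|u\|_q^q\le(q-1)\|u\|_\infty\|u\|_q^q$. Hence
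\begin{equation}\label{short}
\|u(t)\|_\infty\le2\|u_0\|_\infty\qquad\text{for }t\le1/(2\|u_0\|_\infty).
\end{equation}
Apply Proposition \ref{prop:compact} to the solutions of \eqref{reg} with datum $u_0$. The limit is a measure solution on $(0,\infty)$ with the same datum. By \eqref{short} it is a weak solution for small times, and Theorem \ref{thm:loc} identifies it there.
\end{proof}

From now on, \emph{solution} means measure solution.

\section{Mass Comparison}\label{sec:MC}

Without symmetry the mass in a ball does not satisfy a closed equation. The next lemma is our substitute for the comparison principles used in \cite{BK}. Its conclusion contains no error term, and this will be essential.

\begin{lemma}[Moving Spheres]\label{lem:spheres}
Given $\tau,h,c_1,\alpha,\Lambda>0$ there is $\e>0$ with the following property. Let $|\beta|\le\Lambda$, and suppose that
\[
\Omega=\{0\le t\le\tau,\ y_0\le|x|-\beta t\le y_0+h\}
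\]
lies in $\{|x|\ge h\}$ and does not meet $S$. Suppose that $\|u\|_{C^\alpha(\Omega)}\le\Lambda$, $\int_\Omega u\le\e$, and $f\cdot x/|x|\le\beta-c_1$ in $\Omega$. Then
\[
\mu_\tau(B_{y_0+h+\beta\tau})\ge\mu_0(\bar B_{y_0}).
\]
\end{lemma}

\begin{proof}
For $y_0<y<y_0+h$ let $\mathcal U(y)$ and $\mathcal P(y)$ be the integrals of $u$ and $u^m$, with respect to $dS\,dt$, over the surface $|x|=y+\beta t$. Let $G(y)=\mu_\tau(B_{y+\beta\tau})-\mu_0(B_y)$. Test with $\Phi(|x|-\beta t)$, where $\Phi'=-\varphi$ and $0\le\varphi\in C_c^\infty(y_0,y_0+h)$. This gives
\[
\int\varphi G\,dy=\int_\Omega\Big[u\varphi\Big(\beta-f\cdot\frac x{|x|}\Big)-u^m\Big(\varphi'+\frac{d-1}{|x|}\varphi\Big)\Big].
\]
By the H\"older bound, $\sup_\Omega u$ is small when $\e$ is. Therefore $G\ge\mathcal P'+\frac{c_1}2\mathcal U$ in the sense of distributions.

The H\"older bound also shows that the supremum of $u$ on each surface is at most a constant times a positive power of $\mathcal U(y)$. So $\mathcal U\ge c_2\mathcal P^{1-\gamma}$ for some $c_2>0$ and $\gamma\in(0,1)$ which do not depend on $y_0$.

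Suppose $G<0$ everywhere. Then $\mathcal P'\le-\frac12c_1c_2\mathcal P^{1-\gamma}$. At some point of the first third of the interval $\mathcal P\le3\e/h$. If $\e$ is small, $\mathcal P$ must vanish on the last third, and there $G\ge0$. Hence $G(y)\ge0$ for some $y$, which proves the lemma.
\end{proof}

\begin{lemma}[Finite Speed]\label{lem:speed}
There is $C_0\ge1$ such that every solution on $[0,t]$ satisfies
\[
\mu_t(B_{R+C_0t^{1/d}})\ge\mu_0(\bar B_R)\qquad\text{for all }R\ge0.
\]
\end{lemma}

\begin{proof}
First let the solution be defined on $[-1,1]$. Given $\e$ and $L$, there is an annulus of width $3L$ in $\{R\le|x|\le R+C(\e,L)\}$ of mass at most $\e$ at time $0$. By Lemma \ref{lem:time} its middle third has mass at most $\e+C/L^2$ on $[-1,1]$. For $t\ge0$ and away from the edges of this third, Lemma \ref{lem:eps} and Theorem \ref{thm:holder} bound $|f|$ and the H\"older norm of $u$ by a constant $C_1$. This constant is independent of small $\e$ and large $L$. Lemma \ref{lem:spheres} with $\beta=C_1+1$ gives $\mu_1(B_{R+C})\ge\mu_0(\bar B_R)$.

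Now apply this, rescaled, on each interval $[2^{-k-1}t,2^{-k}t]$. Sum the geometric series and use narrow continuity at time $0$.
\end{proof}

\begin{lemma}[Inflow]\label{lem:inflow}
There are $\eta_0>0$ and $\tau_0\ge\sigma/M_c$ with the following property. If
\[
\mu_t(B_{\eta_0})\ge M_c/2\quad\text{and}\quad\mu_t(B_{1/\eta_0}\setminus B_{\eta_0})\le\eta_0\qquad\text{for }0\le t\le\tau_0,
\]
then $\mu_{\tau_0}(B_{1/4})\ge\mu_0(\bar B_2)$.
\end{lemma}

\begin{proof}
Let $\tau'=C_0^{-d}$, so that $\mu_{\tau'}(B_3)\ge\mu_0(\bar B_2)$. Put $c_0=M_c/(4^d\sigma)$ and $\tau_0=\tau'+23/(4c_0)$. Let $\eta_0$ be small. For $t\ge\tau'$ and $1/8\le|x|\le4$, the density is then small and uniformly H\"older continuous, and $f\cdot x/|x|\le-c_0$. Apply Lemma \ref{lem:spheres} on $[\tau',\tau_0]$ with $y_0=3$, $h=1/8$ and $\beta=-c_0/2$.
\end{proof}

Put $\tau_1=\tau_0/(1-2^{-d})$. This is the time needed to apply Lemma \ref{lem:inflow} successively at the scales $1,1/2,1/4,\dots$.

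\begin{definition}
A continuous path $X(t)$ of atoms, with masses $a(t)$, is \emph{$\eta$-isolated at scale $r$} on an interval $J'$ if $\mu_t(B_{r/\eta}(X(t))\setminus\{X(t)\})\le\eta$ for all $t\in J'$. It is then $\eta$-isolated at all smaller scales.
\end{definition}

\begin{lemma}[Isolated Atoms]\label{lem:iso}
There is $\eta_1\in(0,M_c/2)$ such that the following hold when $X$ is $\eta$-isolated at scale $r$ on $J'$ and $\eta\le\eta_1$.
\begin{itemize}
\item[(a)] If $[t,t+\tau_1r^d]\subset J'$, then $a(t+\tau_1r^d)\ge\mu_t(\bar B_r(X(t)))$. In particular $a$ is non-decreasing, and if it is constant then $u=0$ near the path in the interior of $J'$.
\item[(b)] If $[t-2r^d,t]\subset J'$, then $u(t)\le\theta r^{-d}$ in $B_r(X(t))$, where $\theta=\theta(\eta)\to0$ as $\eta\to0$.
\item[(c)] In the interior of $J'$, $X$ is locally Lipschitz and $\dot X=f(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
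Let $|t-s|\le\tau_1r^d$ and $R=\eta^{-1/2}|t-s|^{1/d}$. Apply \eqref{time} between $s$ and each intermediate time to $(x-X(s))\chi((x-X(s))/R)$. As long as the atom stays in $B_R(X(s))$, its displacement is at most $C|t-s|^{2/d}/R+C\eta R$. By continuity,
\begin{equation}\label{slow}
|X(t)-X(s)|\le C\sqrt\eta\,|t-s|^{1/d}.
\end{equation}
For small $\eta_1$, the hypothesis of Lemma \ref{lem:inflow} therefore holds after rescaling about $(s,X(s))$ by any $r'\le r$. It even holds with $\eta_0/2$ in place of $\eta_0$. Apply the lemma at the scales $2^{-k}r$ in turn, and use narrow continuity at the final time. This proves (a). Parts (b) and (c) are proved in the Appendix.
\end{proof}

\section{Persistence of Atoms}\label{sec:persist}

An atom of mass $b$ at $(t_0,x_0)$, with $t_0$ an interior time, is \emph{stable} if for all $t>t_0$ close to $t_0$ there is an atom $X(t)$ of mass at least $b$, with $X(t)\to x_0$ as $t\searrow t_0$. By narrow continuity it is then the only atom near $x_0$. An atom is \emph{critical} if its mass is exactly $M_c$. The goal of this section is the following.

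\begin{proposition}\label{prop:stable}
Every atom of mass greater than $M_c$ of every solution is stable.
\end{proposition}

\subsection{Quiet Solutions}

We first show that supercritical mass must concentrate when the existing atoms absorb nothing.

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $\nu$ be a solution of mass $b>M_c$, with density $U$, and let $\kappa(t)\ge0$ be smooth. Suppose that
\begin{equation}\label{homothetic}
\partial_t\nu+\nabla\cdot(\kappa x\nu)=0,\qquad\text{and}\qquad Uf-\nabla U^m=\kappa xU\ \text{ off }S.
\end{equation}
Then each $\nu_t$ is a single atom.
\end{lemma}

\begin{proof}
The atoms have constant masses and move by $\dot X=\kappa X$. By Lemma \ref{lem:iso}, $U$ vanishes near them and $f(X)=\kappa X$. Fix a time. Then $U$ is continuous, it tends to $0$ at infinity, and $\nabla p=f-\kappa x$ on $\{U>0\}$.

\emph{Step 1: symmetry.} Fix a unit vector $e$. Decompose $\nu=\int m_\iota\,d\Lambda(\iota)$ into pieces as follows. A piece is either an atom, or the length measure on a component of $\{U>h\}$ in a line parallel to $e$. Here $\Lambda$ counts the atoms, and integrates the segments over heights $h>0$ and over lines. Let $z_\iota$ be the $e$-coordinate of the center of a piece.

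The pressure takes the same value at the two ends of a segment. So every piece is in equilibrium:
\[
\int(f-\kappa x)\cdot e\,dm_\iota=0 .
\]
Multiply by $\tanh z_\iota$, integrate in $\iota$, and use that $K$ is odd. Since $\iint|K|\,d\nu\,d\nu<\infty$, we obtain
\[
\kappa\int z_\iota\tanh z_\iota\,\|m_\iota\|\,d\Lambda=\frac12\iint(\tanh z_\iota-\tanh z_{\iota'})\Big[\iint K(x-y)\cdot e\,dm_\iota(x)\,dm_{\iota'}(y)\Big]d\Lambda\,d\Lambda .
\]
For two pieces on different lines, the bracket is the derivative at $z_\iota-z_{\iota'}$ of a convolution of even decreasing functions of one variable. One of them, the restriction of $\N$, is strictly decreasing. So the bracket has sign strictly opposite to $z_\iota-z_{\iota'}$. The same is true of any two atoms, and the remaining pairs form a null set.

The left side is non-negative. Hence $z_\iota$ is almost everywhere a constant $z(e)$, which is $0$ if $\kappa>0$. Since $e$ is arbitrary, there is at most one atom, and $U$ is radial and non-increasing about a point which carries that atom. If the atom exists, then $U\equiv0$, because $U$ vanishes near it.

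\emph{Step 2: there is an atom.} Suppose not. We may take the center to be $0$. With $M_U(r)=\int_{B_r}U$ we have $-\partial_rU^m\ge UM_U/(\sigma r^{d-1})$. Let $W=(b/M_c)V$, so that $\F(W)<0$ by Theorem \ref{thm:HLS}.

Use the variable $s=|B_r|$, and define $\psi(s)$ on $\{U>0\}$ by $M_W(\psi(s))=M_U(s)$. Jensen's inequality gives $\int_0^s(\psi')^{1-m}\ge s(\psi/s)^{1-m}$. Also $(\psi/s)^{m-1}$ is the $(d-2)$-th power of the ratio of the corresponding radii. Hence
\[
\int W^m=\int U^m(\psi')^{1-m}ds\ge\int(-s\,\partial_sU^m)\Big(\frac\psi s\Big)^{1-m}ds\ge\frac1d\int\frac{WM_W}{\sigma r^{d-2}}\,dx .
\]
By Newton's theorem the right side equals $\frac{m-1}2\int W\,\N*W$. So $\F(W)\ge0$, a contradiction.
\end{proof}

Suppose that quiet solutions $\mu^n$ converge to $\nu$ and that $\iint|v^n-\kappa x|^2d\mu^n_t\,dt\to0$ over a region. Then $(v^n-\kappa x)\mu^n\to0$ in total variation, so \eqref{homothetic} holds in that region.

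\begin{lemma}\label{lem:select}
Let $b>a>M_c$. Suppose that $\mu^n\to b\delta_0$ on $(1,3)$, that $\mu^n$ is quiet in $(1,3)\times B_2$, and that $\int_1^3\!\int_{B_2}|v^n|^2d\mu^n_t\,dt$ is bounded. Then for large $n$, $\mu^n$ has an atom of mass at least $a$ in $(1,3)\times B_2$.
\end{lemma}

\begin{proof}
Suppose this fails along a subsequence. Let $\lambda_n(t)>0$ be the least radius of a closed ball in $\bar B_1$ of mass at least $a$. Then $\lambda_n(2)\to0$. Starting from $t=2$, replace $t$ by $t+\tau_0\lambda_n(t)^d$ as long as this at least halves $\lambda_n$. The process stops, since otherwise it produces an atom of mass at least $a$. We find $t_n\to2$ and a ball $\bar B_{r_n}(x_n)$ of mass at least $a$ at time $t_n$, with $r_n\to0$, $x_n\to0$ and $\lambda_n(t_n+\tau_0r_n^d)>r_n/2$.

Rescale about $(t_n,x_n)$ by $r_n$. This multiplies $\iint|v^n|^2d\mu^n_t\,dt$ by $r_n^{d-2}$. A limit therefore satisfies \eqref{homothetic} with $\kappa=0$, and it has mass at least $a$ in $\bar B_1$. By Lemma \ref{lem:rigid} it is a stationary atom at some $z\in\bar B_1$. For large $n$, Lemma \ref{lem:inflow} applies with center $z$ and gives $\lambda_n(t_n+\tau_0r_n^d)\le r_n/4$. This is a contradiction.
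\end{proof}

\begin{lemma}\label{lem:quiet}
Let $b>a>M_c$. Let $\mu^n$ be solutions on $[0,n]$, quiet in $(0,n)\times B_n$, with $\mu^n_0\to b\delta_0$ vaguely. Then for large $n$, $\mu^n$ has an atom of mass at least $a$ in $(0,n)\times B_n$.
\end{lemma}

\begin{proof}
Suppose not, and let $\mu^n\to\nu$ along a subsequence. By Lemma \ref{lem:speed}, $\nu_t$ is supported in $\bar B_{C_0t^{1/d}}$. Thus $I(t)=\int|x|^2d\nu_t$ has the form $t^{2/d}y(\log t)$ with $0\le y\le C$.

Fix an integer $L$ and put $R=2C_0e^{(2L+1)/d}$. On $[e^{-1},e^{2L+1}]$ we may apply Lemma \ref{lem:energy} to $\mu^n$ at scale $R$, and the errors tend to $0$. Expanding the square and using \eqref{energy}, we find that in the sense of distributions
\[
\int\Big|\tilde v^n-\frac x{dt}\Big|^2dw^n\longrightarrow-\frac{I''}{2(d-2)}-\frac{I'}{dt}+\frac I{d^2t^2}=-\frac{t^{2/d-2}}{2(d-2)}(y''+y') .
\]
Test with $t^{1-2/d}\vartheta(\log t)$, where $\vartheta$ is a cut-off equal to $1$ on $[0,2L]$ and supported in $[-1,2L+1]$. Since $y$ is bounded,
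\[
\limsup_{n\to\infty}\int_1^{e^{2L}}t^{1-2/d}\int_{B_R}\Big|v^n-\frac x{dt}\Big|^2d\mu_t^n\,dt\le C ,
\]
with $C$ independent of $L$. For large $n$, one of the intervals $[e^{2k},3e^{2k}]$, $0\le k<L$, contributes at most $2C/L$.

The integral is invariant under rescaling about the origin. Rescale this interval to $[1,3]$, and let $L\to\infty$ with $n=n(L)$ large. The new sequence still has initial values tending to $b\delta_0$, and
\[
\int_1^3\!\!\int_{B_{R_0}}\Big|v^n-\frac x{dt}\Big|^2d\mu^n_t\,dt\to0,\qquad R_0=2C_03^{1/d}.
\]
Its limits are supported in $\bar B_{R_0/2}$ and satisfy \eqref{homothetic} on $(1,3)$. By Lemma \ref{lem:rigid} and conservation of the center of mass they equal $b\delta_0$. Lemma \ref{lem:select} now gives a contradiction.
\end{proof}

\subsection{Atoms of Nearly Critical Mass}

The previous lemmas fail at the critical mass, because of the stationary solution $V$. We treat this case by looking backward in time.

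\begin{lemma}\label{lem:crit}
There is $\eta_2>0$ with the following property. Every atom $(t_0,x_0)$ of mass $b\le M_c+\eta_2/2$, with $t_0$ interior, is the center of a cylinder in which:
\begin{itemize}
\item[(a)] there is at most one atom at each time, and its mass is non-decreasing along the set of times at which it exists;
\item[(b)] if $b=M_c$, there is a critical atom at every time before $t_0$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: a solution $\nu$ on $(-\infty,0]$ with $\nu_0=M_c\delta_0$ is constant.} Its center of mass is $0$, so at each time it either equals $M_c\delta_0$ or has no atom. Let $(t_1,t_2)$ be a maximal interval of the second kind. The density is bounded on compact subintervals. The second moment $I$ is finite and tends to $0$ at $t_2$, by \eqref{time}. The virial identity and Theorem \ref{thm:HLS} give $I'=2(d-2)\F\ge0$. So $I=0$ on $(t_1,t_2)$, which is absurd.

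\emph{Step 2: proof of (a).} Suppose that $(T,X)\in S$, that $\mu_T(B_{r/\eta_2}(X))\le M_c+\eta_2$, and that $\mu$ is defined on $[T-r^d/\eta_2,T]$. By Step 1 and Proposition \ref{prop:compact}, if $\eta_2$ is small then the rescaling about $(T,X)$ by any $r'\le r$ is close to $M_c\delta_0$ on $[-\tau_1,0]$. Applying Lemma \ref{lem:inflow} at the scales $2^{-k}r$ gives
\begin{equation}\label{back}
M_c/2\le\mu_{T-\tau_1r^d}(\bar B_r(X))\le\mu_T(\{X\}).
\end{equation}
Take $\eta_2<M_c/2$. Choose a ball about $x_0$ which has mass at most $M_c+\eta_2$ at all times near $t_0$. In a sufficiently small cylinder, \eqref{back} applies to each singular point and each earlier time. By its first inequality, an atom at the earlier time lies in $\bar B_r(X)$. The second inequality then gives (a).

\emph{Step 3: proof of (b).} Shrinking the time interval, we may assume that the atoms stay in the inner half of the ball. If (b) fails, consider the first singular time after an atom-free one. By (a) the atom that appears is critical. After a translation we have $\mu_0(\{0\})=M_c$, and no atoms near $x=0$ for small $t<0$.

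Let $r(t)=(|t|/\tau_1)^{1/d}$. Let $\zeta=\zeta_0(|x|/r)$, where $\zeta_0$ is smooth, non-increasing, equal to $1$ on $[0,1/2]$, equal to $0$ on $[1,\infty)$, and convex near $1$. Put $w=\zeta u$, let $Y$ be its center of mass, and let $I=\int|x-Y|^2w>0$. By \eqref{back}, $\|w\|_1\le M_c$, so $\F(w)\ge0$.

By Step 1 the rescalings about the origin converge to $M_c\delta_0$ for negative times. Let $g=K*((1-\zeta)\mu_t)$. As $t\nearrow0$, the H\"older convergence in Proposition \ref{prop:compact} gives $Y=o(r)$ and $|\nabla g|=o(r^{-d})$ in $B_r$. On the support of $\nabla\zeta$ it gives $u=o(r^{-d})$ and $f=M_cK+o(r^{1-d})$. We compute
\begin{align*}
I'={}&\int|x-Y|^2u\,(\zeta_t+f\cdot\nabla\zeta)+\int u^m\big(|x-Y|^2\Delta\zeta+4(x-Y)\cdot\nabla\zeta\big)\\
&+2d\int\zeta u^m-(d-2)\int w\,\N*w+2\int w\,(x-Y)\cdot(g(x)-g(Y)).
\end{align*}
Since $\tau_1\ge\sigma/M_c$, we have $\zeta_t+f\cdot\nabla\zeta\ge cr^{1-d}|\nabla\zeta|$. Also $\Delta\zeta\ge-Cr^{-2}\zeta-Cr^{-1}|\nabla\zeta|$. So the first line is at least $-o(r^{-d})I$. The second line is at least $2(d-2)\F(w)-o(r^{-d})I$.

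Hence $I'\ge-I/(d|t|)$ for small $|t|$, and $I/|t|^{1/d}$ stays bounded below as $t\nearrow0$. This contradicts $I\le Cr^2=C|t|^{2/d}$.
\end{proof}

Let $Q(t)$ be the sum of the squares of the masses of the atoms of $\mu_t$. It is upper semicontinuous and at most $M^2$.

\begin{lemma}\label{lem:count}
Suppose that all atoms of $\mu$ of mass greater than $M_c$ are stable. Then the number of critical atoms is non-increasing. On an open interval where this number is constant:
\begin{itemize}
\item[(a)] all atoms are stable, and $Q$ is non-decreasing;
\item[(b)] every time at which $Q$ jumps by less than $M_c\eta_1/2$ has a neighborhood on which all atoms lie on $\eta_1$-isolated paths;
\item[(c)] if $Q$ is constant, then $\mu$ is quiet.
\end{itemize}
\end{lemma}

\begin{proof}
At times close to $t$, all atoms lie close to atoms of $\mu_t$. Just after $t$ there is no critical atom near a supercritical one, by stability, and at most one near a critical one. Just before $t$ there is a critical atom near each critical one, by Lemma \ref{lem:crit}(b). So the number is non-increasing.

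If the number is constant, each critical atom must be continued by a critical atom. Thus all atoms are stable, and $Q(t')\ge Q(t)$ for $t'>t$ close to $t$. Together with upper semicontinuity this gives (a).

Let $\mu_T$ have an atom of mass $b$. Suppose that, along a sequence of times $t\nearrow T$, all nearby atoms have mass at most $b-\eta_1/2$. Then $Q(T-)\le Q(T)-b\eta_1/2$. If there is no such sequence, then at all times near $T$ one atom carries all but $\eta_1$ of the nearby mass. Its path is continuous because $S$ is closed. This proves (b). Part (c) follows from (b) and Lemma \ref{lem:iso}(a).
\end{proof}

\subsection{Induction on the Mass}

Let $H(a)$ be the statement that, in every solution, all atoms of mass in $(M_c,a]$ are stable.

\begin{proposition}[Formation of Atoms]\label{prop:form}
Assume $H(a)$, where $a>M_c$. There is $L=L(d,M,a)$ such that every solution on $[0,L]$ with
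\[
\mu_0(\bar B_1)\ge a,\qquad\mu_t(B_L)\le a+\eta_1/2\quad\text{for }0\le t\le L,
\]
has an atom of mass at least $a$ in $[0,L]\times B_L$.
\end{proposition}

\begin{proof}
Call a sequence of solutions $\mu^n$ on $[0,n]$ \emph{bad} if $\mu^n_0(\bar B_1)\ge a$ and $\mu^n_0(B_n)\le a+\eta_1/2$, but no closed ball of radius $1/2$ centered in $B_n$ has mass at least $a$ at any time in $[0,n]$. It suffices to show that bad sequences do not exist. Indeed, the radius of a ball of mass $a$ can then be halved repeatedly, and the waiting times and displacements form geometric series.

Fix $a_-<a$ with $a_->\max(M_c,a-\eta_1/4)$. Let $\mathcal C$ be the class of solutions $\nu$ on $[0,\infty)$ which have mass at most $a+\eta_1/2$, satisfy $\nu_0(\bar B_1)\ge a$, and have no atom of mass at least $a_-$ at any positive time.

\emph{Step 1: every limit $\nu$ of a bad sequence belongs to $\mathcal C$.} All atoms of $\nu$ have mass at most $a$. Suppose that one has mass at least $a_-$ at a time $t_1>0$. By $H(a)$ and upper semicontinuity such an atom $X(t)$ exists for all $t\ge t_1$. It is $\eta_1$-isolated at every scale.

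By Lemma \ref{lem:speed} there is $k$ with $\mu^n_{t_1}(\bar B_{2^k}(X(t_1)))\ge a$ for all $n$. As noted after \eqref{slow}, $\nu$ satisfies the hypothesis of Lemma \ref{lem:inflow} with room to spare. So for large $n$ we may apply that lemma to $\mu^n$ at the scales $2^k,2^{k-1},\dots,1$. We obtain a ball of radius $1/4$ and mass at least $a$, which is impossible.

\emph{Step 2: restarting.} For $\nu\in\mathcal C$ let $\lambda(t)$ be the least radius of a closed ball of $\nu_t$-mass at least $a$. It is finite by Lemma \ref{lem:speed}, and it is positive for $t>0$. For all $n$ and $T>0$ there is $t\ge T$ with
\[
\lambda(s)>\lambda(t)/2\qquad\text{for }t\le s\le t+n\lambda(t)^d .
\]
Otherwise repeated halving would produce an atom of mass at least $a$. The rescaling by $\lambda(t)$, about the time $t$ and the center of a minimal ball, qualifies as the $n$-th term of a bad sequence.

\emph{Step 3: an extremal element.} Suppose $\mathcal C$ is not empty. By $H(a)$ and Lemma \ref{lem:count}, for each $\nu\in\mathcal C$ the function $Q$ is eventually non-decreasing. Let $Q^*$ be the supremum over $\mathcal C$ of $\lim_{t\to\infty}Q(t)$.

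By Step 2 there is a bad sequence whose $n$-th term has total mass at most $a+\eta_1/2$ and satisfies $Q\ge Q^*-1/n$ at all times. By Lemma \ref{lem:speed} its atoms lie in $B_{1+C_0t^{1/d}}$, so they cannot escape to infinity. A limit $\nu\in\mathcal C$ therefore has $Q\ge Q^*$ at all times. Since its $Q$ is eventually non-decreasing with limit at most $Q^*$, it is eventually constant.

By Lemma \ref{lem:count}(c), $\nu$ is quiet after some time $T$. Rescale about $(T,0)$ by radii tending to infinity. The initial values converge to $b\delta_0$ with $b\ge a>a_-$. Lemma \ref{lem:quiet} gives an atom of mass at least $a_-$, contradicting $\nu\in\mathcal C$. So $\mathcal C$ is empty, and by Step 1 there is no bad sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
Consider first an atom $(t_0,x_0)$ of mass $b\in(M_c,M_c+\eta_2/2]$, and the cylinder of Lemma \ref{lem:crit}. Suppose there is a maximal open interval of times after $t_0$ on which the cylinder has no atom. At its left endpoint there is an atom of mass at least $b$. Rescale about this atom by radii tending to $0$. Lemma \ref{lem:quiet} yields an atom inside the interval. So no such interval exists, and Lemma \ref{lem:crit}(a) gives $H(M_c+\eta_2/2)$.

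Now assume $H(a)$, and consider an atom $(t_0,x_0)$ of mass $b\in(a,a+\eta_1/4]$. Choose $\rho,\tau>0$ such that, for $t_0\le t\le t_0+\tau$, the ball $B_{2\rho}(x_0)$ has mass at most $a+\eta_1/2$ and all its atoms lie in $B_\rho(x_0)$. The set of times at which this ball has an atom of mass at least $a$ is closed.

Suppose that $(t_1,t_2)$ is a gap in this set. For $t>t_1$, Lemma \ref{lem:speed} gives a ball of radius $r=C_0(t-t_1)^{1/d}$ and mass at least $a$. If $t$ is close to $t_1$, Proposition \ref{prop:form} gives an atom of mass at least $a$ in $[t,t+Lr^d]\subset(t_1,t_2)$. So there are no gaps. The atom is then $\eta_1$-isolated, and its mass is non-decreasing by Lemma \ref{lem:iso}(a). This proves $H(a+\eta_1/4)$. Finitely many steps reach $H(M)$.
\end{proof}

A solution which is bounded for small times has no critical atoms at those times. By Lemma \ref{lem:count} it never has any. Hence \emph{all of its atoms have mass greater than $M_c$ and are stable}.

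\section{Uniqueness}\label{sec:unique}

\begin{proposition}\label{prop:unique}
Let $\mu^1,\mu^2$ be solutions on a neighborhood of $t=0$, with $\mu^1_0=\mu^2_0$. If all atoms of this measure have mass greater than $M_c$, then $\mu^1_t=\mu^2_t$ for small $t>0$.
\end{proposition}

We fix a small $\theta>0$ at the end of the proof. The constants $C,c$ below do not depend on $\theta$, or on the parameter $\rho$ introduced shortly.

\subsection{Preliminaries}

Let $x_j$ and $b_j$ be the positions and masses of the atoms at time $0$. By Proposition \ref{prop:stable} they are continued by atoms $X^i_j(t)$, $i=1,2$. Let $\delta_i=\min(1,\min_j|x-X^i_j(t)|)$. After rescaling by a small radius we may assume the following for $0\le t\le1$. The $x_j$ are at least $1/\theta$ apart, the masses are within $\theta$ of $b_j$, and
\begin{equation}\label{apriori}
u_i\le\theta\min(\delta_i^{-d},t^{-1}),\qquad|\nabla^k(K*u_i)|\le\theta\delta_i^{1-d-k}\ \ (k=0,1),\qquad|\dot X^i_j|\le\theta t^{1/d-1}.
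\end{equation}

To see this, note that stability and narrow continuity give $\sup_x\int_{B_s(x)}u_i(t)\to0$ as $s\to0$ and $t\searrow0$. Take any rescalings, by radii tending to $0$, about times tending to $0^+$ and about points at least one radius away from the atoms. At the new time $0$ their densities tend to $0$ vaguely. By Proposition \ref{prop:compact} they also tend to $0$ in a H\"older norm near the origin. This gives the bounds involving $\delta_i$. Lemma \ref{lem:iso}(b) then gives $u_i\le\theta/t$. The bound on $\dot X^i_j$ follows from Lemma \ref{lem:iso}(c) and $|K*u|\le C\|u\|_\infty^{1-1/d}$, after decreasing the radius.

Let $0<\rho<1/100$, and define
\[
\ell=(t+\rho^d)^{1/d},\qquad Z_j(t)=X_j^1(\max(t,\rho^d)),\qquad\delta=\min(1,\min_j|x-Z_j(t)|).
\]
Then $|Z_j-X^1_j|\le C\theta\rho$ and $|\dot Z_j|\le2\theta\ell^{1-d}$. Let $[0,T]\subset[0,1]$ be the largest interval on which $|X^2_j-Z_j|\le\rho/2$ for all $j$. We call the balls $\bar B_\rho(Z_j)$ the \emph{cores}.

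From now on $f=K*\mu^1$. On $[0,T]$ we have
\begin{equation}\label{ubound}
u_i\le C\theta\min(\delta^{-d},\ell^{-d})\qquad\text{where }\delta\ge3\rho/4.
\end{equation}
Where $\rho\le\delta=|x-Z_j|<1$ we have, for all $\xi\in\R^d$,
\begin{equation}\label{stretch}
\delta_t+f\cdot\nabla\delta\le-\Big(\frac{b_j}\sigma-C\theta\Big)\delta^{1-d}+2\theta\ell^{1-d},\qquad \xi\cdot\nabla f\,\xi\le\Big(\frac{(d-1)b_j}\sigma+C\theta\Big)\frac{|\xi|^2}{\delta^d}.
\end{equation}
Where $\delta=1$ we have $|\nabla f|\le C$.

Put $\pi=\mu^1-\mu^2$, $w=u_1-u_2$, $q=u_1^m-u_2^m$ and $H=K*\pi$. Outside the cores,
\[
w_t+\nabla\cdot(wf)=\nabla\cdot G,\qquad G=\nabla q-u_2H .
\]
Inside the cores, set $G=0$ and modify $f$ to be Lipschitz. Then $G\in L^2_{t,x}$ by the Caccioppoli inequality. Let $\xi\in C([0,T];L^2)$ solve the linear transport system
\begin{equation}\label{xi}
\xi_t+(f\cdot\nabla)\xi+(\nabla\cdot f)\xi-(\xi\cdot\nabla)f=G,\qquad\xi(0)=0 .
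\end{equation}

\begin{lemma}\label{lem:dual}
If $\phi$ is Lipschitz, compactly supported and constant on each core at time $t$, then $\int\phi\,d\pi_t=-\int\xi(t)\cdot\nabla\phi$.
\end{lemma}

\begin{proof}
Solve $\phi_s+f\cdot\nabla\phi=0$ backward from time $t$. By \eqref{stretch} no characteristic leaves a core, so $\phi(s)$ is constant on each core. By approximation it is admissible in \eqref{weak} for both solutions, and
\[
\frac d{ds}\int\phi\,d\pi=-\int G\cdot\nabla\phi .
\]
Equation \eqref{xi} is dual to the equation for $\nabla\phi$, so $\frac d{ds}\int\xi\cdot\nabla\phi=\int G\cdot\nabla\phi$. Both $\pi$ and $\xi$ vanish at $s=0$.
\end{proof}

Let $\zeta_j$ be a cut-off equal to $1$ on $B_{2\rho}(Z_j)$ and supported in $B_{3\rho}(Z_j)$, and let $\zeta=\sum\zeta_j$. Lemma \ref{lem:dual} gives $\nabla\cdot\xi=w$ outside the cores, and
\begin{equation}\label{decomp}
\pi=\nabla\cdot((1-\zeta)\xi)+\sum_j\pi_j,\qquad\pi_j=\zeta_j\pi+\xi\cdot\nabla\zeta_j .
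\end{equation}
Each $\pi_j$ is supported in $B_{3\rho}(Z_j)$ and has total mass zero. Let $P_j=\int(x-Z_j)\,d\pi_j$ be its dipole moment.

Take $\psi_j\in C_c^\infty(B_3(x_j);\R^d)$ equal to $x-x_j$ on $B_2(x_j)$, and put $\Pi_j=\int\psi_j\,d\pi$. We write $P$ and $\Pi$ for the collections of these vectors. With the weight $\omega=(\delta-\rho)_+^{2d-1}$, define
\[
E=\int\omega|\xi|^2,\qquad\D=\int\omega\delta^{-d}|\xi|^2\ge E,\qquad\mathcal V=\int\omega(1-\zeta)qw\ge0 .
\]
Cauchy-Schwarz, applied separately where $\delta\le\ell$ and where $\delta>\ell$, gives
\[
\Big(\int_{B_3(x_j)\cap\{\delta>2\rho\}}|\xi|\Big)^2\le C\min\big(\D,\ \ell\D+\ell^{1-d}E\big).
\]
Similarly $(\int_{2\rho<\delta<3\rho}|\xi|)^2\le C\rho\D$. Testing \eqref{decomp} with $\psi_j$, we conclude that
\begin{equation}\label{dipole}
|P|^2\le C\min\big(|\Pi|^2+\D,\ \Gamma\big),\qquad\Gamma:=|\Pi|^2+\ell\D+\ell^{1-d}E,\qquad\|\pi_j\|^2\le C+C\D/\rho .
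\end{equation}

\subsection{The Weighted Estimate}

\begin{lemma}\label{lem:weighted}
If $\theta$ is small, then for $t\le T$
\begin{equation}\label{main}
E(t)+|\Pi(t)|^2+\int_0^t\D\le C\rho^{7/2}\ell(t)^{d-5/2}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Transport.} By \eqref{xi},
\[
\frac12E'=\frac12\int(\omega_t+f\cdot\nabla\omega)|\xi|^2+\int\omega\Big(\xi\cdot\nabla f\,\xi-\frac12(\nabla\cdot f)|\xi|^2\Big)+\int\omega\,\xi\cdot G .
\]
In \eqref{stretch}, the term $2\theta\ell^{1-d}$ is at most $C\theta\delta^{1-d}$ if $\delta\le2\ell$, and at most $2\theta\ell^{-d}(\delta-\rho)$ otherwise. So where $\delta<1$,
\[
\frac12(\omega_t+f\cdot\nabla\omega)\le-\Big(d-\frac12\Big)\Big(\frac{b_j}\sigma-C\theta\Big)\frac\omega{\delta^d}+C\theta\frac\omega{\ell^d}.
\]
The coefficient $d-\frac12$ exceeds the stretching coefficient $d-1$, and $\nabla\cdot f=-u_1$ is controlled by \eqref{ubound}. Hence
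\begin{equation}\label{transport}
\frac12E'+c\D\le C(1+\theta\ell^{-d})E+\int\omega\,\xi\cdot\nabla q-\int\omega u_2\,\xi\cdot H .
\end{equation}

\emph{Diffusion.} Split $q=(1-\zeta)q+\zeta q$. Where $\delta\ge2\rho$ we have $|\nabla\omega|\le C\omega/\delta$ and $q^2\le C\theta^{m-1}\delta^{2-d}qw$. Thus
\[
\int\omega\,\xi\cdot\nabla((1-\zeta)q)=-\mathcal V-\int(1-\zeta)q\,\xi\cdot\nabla\omega\le-\frac12\mathcal V+C\theta^{m-1}\D .
\]
The other part is at most $\frac c8\D+C\mathcal R$, where
\[
\mathcal R=\rho^{3d-1}\int_{\rho<\delta<3\rho}\big(|\nabla q|^2+\rho^{-2}q^2\big).
\]
After rescaling by $\rho$, the densities near this annulus are at most $C(\rho/\ell)^d$ and the drifts are bounded. By the Caccioppoli inequality, on every time interval of length at most $\rho^d$,
\begin{equation}\label{R}
\int\mathcal R\,dt\le C\rho^{d+1}(\rho/\ell)^{2d}\le C\rho^d\cdot\rho^4\ell^{-3}.
\end{equation}
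The values of $\ell$ on such an interval are comparable.

\emph{Attraction.} The last term of \eqref{transport} is at most $\frac c8\D+C\int W|H|^2$, where
\[
W=\omega\delta^du_2^2\le C\theta^2\delta^{d-1}\min(1,\delta/\ell)^{2d}.
\]
Where $\delta\ge6\rho$, \eqref{decomp} and Taylor's formula give
\[
|H|\le|K*\nabla\cdot((1-\zeta)\xi)|+C\sum_j\Big(\frac{|P_j|}{|x-Z_j|^d}+\frac{\rho^2(1+\|\pi_j\|)}{|x-Z_j|^{d+1}}\Big).
\]
This also holds where $\rho\le\delta\le6\rho$, since there $|H|\le C\rho^{1-d}$.

The weight $\delta^{d-1}$ is in the Muckenhoupt class $A_2$, with constant at most $C$. So the singular integral $K*\nabla\cdot$ is bounded on $L^2(\delta^{d-1}dx)$ \cite{CF}, and the first term contributes at most $C\theta^2\D$. Direct integration gives
\[
\int W|x-Z_j|^{-2d}\le C\theta^2\ell^{-1},\qquad\int W|x-Z_j|^{-2d-2}\le C\theta^2\ell^{-3}.
\]
Using \eqref{dipole} and $\rho\le\ell\le2$, we obtain
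\[
\int W|H|^2\le C\theta^2\big(\D+\ell^{-d}(E+|\Pi|^2)+\rho^4\ell^{-3}\big).
\]

\emph{Centers of mass.} Let $\psi$ be a component of some $\psi_j$. It is admissible in \eqref{weak}, so
\[
\frac d{dt}\int\psi\,d\pi=\int q\Delta\psi+\int\Psi\,d\pi,\qquad\Psi(x)=\frac12\int K(x-y)\cdot(\nabla\psi(x)-\nabla\psi(y))\,d(\mu^1+\mu^2)(y).
\]
The first integral is at most $C\mathcal V^{1/2}$, because $\delta=1$ on the support of $\Delta\psi$.

The kernel defining $\Psi$ vanishes when $x$ and $y$ lie in the same ball $B_2(x_k)$. So $\Psi$ has bounded first and second derivatives in each $B_1(x_k)$. Outside these balls $|\nabla\Psi|\le C|x|^{1-d}*(\mu^1+\mu^2)$. This is bounded in $L^2$ there, by \eqref{ubound} and because $2(d-1)>d$. Now \eqref{decomp} and \eqref{dipole} give $|\int\Psi\,d\pi|\le C(\D^{1/2}+|\Pi|+\rho^2)$. Therefore
\[
\frac12(|\Pi|^2)'\le\frac c8\D+\frac12\mathcal V+C|\Pi|^2+C\rho^4 .
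\]

\emph{Conclusion.} For small $\theta$, the quantity $\mathcal E=E+|\Pi|^2$ satisfies
\[
\mathcal E'+c\D\le C(1+\theta\ell^{-d})\mathcal E+C\rho^4\ell^{-3}+C\mathcal R,\qquad\mathcal E(0)=0 .
\]
We have $\rho^4\ell^{-3}\le\rho^{7/2}\ell^{-5/2}$ and $dt=d\,\ell^{d-1}d\ell$. Gronwall's inequality and \eqref{R} bound the left side of \eqref{main} by
\[
C\rho^{7/2}\ell(t)^{C\theta}\int_0^{2\ell(t)}s^{d-7/2-C\theta}ds .
\]
Since $d\ge3$, this gives \eqref{main} for small $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
We claim that $T=1$. For $t\ge\rho^d$ we have $Z_j=X^1_j$, and the densities have mass at most $C\theta$ in $B_{3\rho}(Z_j)$. The definition of $P_j$ and \eqref{dipole} therefore give
\begin{equation}\label{position}
|X^2_j-Z_j|\le C\theta\rho+C\Gamma^{1/2}.
\end{equation}
Suppose $T<1$. Then $|X_j^2(T)-Z_j(T)|=\rho/2$ for some $j$. Write $\ell=\ell(T)$. By \eqref{apriori} both points are within $C\theta\ell$ of $x_j$, so
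\begin{equation}\label{late}
\ell\ge c\rho/\theta .
\end{equation}
Consider the interval $[T-\rho\ell^{d-1},T]$, which lies in $[T/2,T]\cap[\rho^d,1]$ when $\theta$ is small. By the bound on the speeds, $|X_j^2-Z_j|\ge\rho/4$ on this interval. So $\Gamma\ge c\rho^2$ there, by \eqref{position}. Integrating and using \eqref{main},
\[
c\rho^3\ell^{d-1}\le\int\Gamma\,dt\le C\rho^{7/2}\ell^{d-3/2}.
\]
Thus $\ell\le C\rho$. This contradicts \eqref{late} once $\theta$ is small enough, and we now fix $\theta$. Hence $T=1$ for every $\rho$.

Let $t\le1$, and let $\phi\in C_c^\infty$ be constant near each $X^1_j(t)$. For small $\rho$, Lemma \ref{lem:dual} and \eqref{main} give $|\int\phi\,d\pi_t|\le C(\phi)\rho^{7/4}$. Let $\rho\to0$. Such functions $\phi$ are uniformly dense in $C_c$, so $\pi_t=0$.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorems \ref{thm:GWP} and \ref{thm:approx}]
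Existence was shown in \S\ref{sec:GE}. Suppose that two solutions agree with the weak solution for small times. The set of $t$ up to which they agree is closed. By the end of \S\ref{sec:persist} they have no critical atoms, so this set is open by Proposition \ref{prop:unique}. This proves uniqueness. It also identifies $\mu$ with the weak solution on $(0,T_+)$.

In Theorem \ref{thm:approx}, Proposition \ref{prop:compact} and \eqref{short} show that every subsequence has a limit which is a measure solution, with datum $u_0$, bounded for small times. By uniqueness this limit is $\mu$. The masses converge, so the convergence is narrow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Part (i) was proved in \S\ref{sec:persist}. Call a time exceptional if $Q$ jumps there by at least $M_c\eta_1/2$. By Lemma \ref{lem:count} there are at most $2M^2/(M_c\eta_1)$ such times, and near any other time all atoms are $\eta_1$-isolated. Lemma \ref{lem:iso} then gives the assertions of (ii). If $T_+<\infty$, then $\mu_{T_+}$ has an atom, since otherwise $u$ would be bounded up to $T_+$. So $T_+$ is the first exceptional time.

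Suppose that (iii) fails. Then Theorem \ref{thm:loc} gives $\int_0^{T_+}\!\int u|v|^2<\infty$. Rescale, by radii tending to $0$, about an atom of $\mu_{T_+}$, of mass $b>M_c$. Translate so that $T_+$ becomes the time $3$. The rescaled dissipation tends to $0$, so the limit is constant in time and equals $b\delta_0$. Lemma \ref{lem:select} gives an atom before $T_+$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
Proposition \ref{prop:form} now holds for every $a>M_c$. If $u_0$ is supported in a ball of radius $R$, take $a=M$. An atom of mass $M$ forms by the time $LR^d$. It persists, and it lies at $\bar x$.

In general, take $a<M$ with $a>\max(M_c,M-\eta_1/2)$. Some ball has mass at least $a$ initially, so an atom of mass at least $a$ forms at a finite time $t_1$. It persists and is $\eta_1$-isolated at every scale. By Lemma \ref{lem:iso}(a) and the finiteness of the second moment,
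\[
M-a_1(t_1+\tau_1r^d)\le\mu_{t_1}\big(\R^d\setminus\bar B_r(X_1(t_1))\big)=o(r^{-2}).
\]
Finally, the second moment is $O(t^{2/d})$, so
\[
a_1|X_1-\bar x|\le\int|x-\bar x|\,u\le(M-a_1)^{1/2}\Big(\int|x-\bar x|^2d\mu_t\Big)^{1/2}=o(1).\qedhere
\]
\end{proof}

\section*{Appendix: The Density Near an Isolated Atom}

We prove parts (b) and (c) of Lemma \ref{lem:iso}.

\begin{proof}[Proof of (b)]
Rescale so that $r=1$ and the time interval is $[-1,1]$. Extend $X$ by constants, and let $X_s$ be its mollification in time at scale $s^d$. By \eqref{slow},
\[
|X_s-X|+s|\partial_sX_s|+s^2|\partial_s^2X_s|+s^d|\partial_tX_s|\le C\sqrt\eta\,s .
\]
For $x\ne X(t)$ define $\delta(t,x)>0$ by $|x-X_\delta(t)|=\delta$. By the implicit function theorem $\delta$ is smooth. As $\eta\to0$,
\[
\frac\delta{|x-X|}\to1,\qquad\nabla\delta-\frac{x-X}{|x-X|}\to0,\qquad\delta^{d-1}\delta_t\to0
\]
uniformly, and $|\nabla^2\delta|\le C/\delta$.

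Fix a small $\theta$ and put $c_1=M_c/(2\sigma)$. Let $\eta$ be small. In the region $0\le t\le1$, $\delta\le2$, Lemma \ref{lem:eps} gives
\[
u\le\frac{\theta}{2(1+c_1)}\,\delta^{-d},\qquad\text{and hence}\qquad\delta_t+f\cdot\nabla\delta\le-c_1\delta^{1-d}.
\]
Use the barrier $\bar u=\theta/(\delta^d+c_1t)$. It satisfies
\[
\bar u_t+f\cdot\nabla\bar u\ge c_1\theta^{-1}\bar u^2,\qquad|\Delta\bar u^m|\le C\theta^{-2/d}\bar u^2 .
\]
Since $d>2$, we get $\bar u_t+f\cdot\nabla\bar u-\Delta\bar u^m\ge\bar u^2$ for small $\theta$. Moreover $u<\bar u$ when $t=0$ and when $1\le\delta\le2$.

The equation is uniformly parabolic near the set $\{u\ge\bar u\}$, and $\nabla\cdot f=-u$. By Kato's inequality, $z=(u-\bar u)_+$ satisfies
\[
z_t+\nabla\cdot(zf)\le\Delta(u^m-\bar u^m)_++\bar uz .
\]
Test with $\delta^{d+1}$, cut off where $\delta\le s$. Since $u\le\theta\delta^{-d}$, the cut-off errors are $O(s)$. Letting $s\to0$,
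\[
\frac d{dt}\int_{\delta<2}\delta^{d+1}z\le\int_{\delta<2}\delta\,z\,\big(-c_1+C\theta^{m-1}+\theta\big)\le0 .
\]
So $z\equiv0$, and $u(1)\le\theta/c_1$ where $\delta<2$.
\end{proof}

\begin{proof}[Proof of (c)]
By (b) and Lemma \ref{lem:eps}, $u$ is locally bounded near the path. Test \eqref{weak} with the components of $\phi=(x-X_s(t))\chi((x-X_s(t))/s)$. The atom lies in the region where $\phi$ is affine. The density contributes $O(s)$ to each term, because $|\dot X_s|+|f|\le Cs^{1-d}$ on the support of $\phi$ away from the atom. Hence
\[
a(t)\big(f(X)-\dot X_s\big)=\frac d{dt}\int\phi\,d\mu_t+O(s),\qquad\int\phi\,d\mu_t=O(s).
\]
The mass $a$ is monotone and at least $M_c$. Divide by it, integrate by parts in time, and let $s\to0$. This gives $X(t_2)-X(t_1)=\int_{t_1}^{t_2}f(X)\,dt$, and $f(X)$ is locally bounded.
\end{proof}

\end{document}
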